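\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\erf}{erf}

\title{Threshold Dynamics of Arbitrary Order Past Singularities of\\ Two Phase Motion by Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The threshold dynamics algorithm of Merriman, Bence, and Osher is valued for passing through topological changes, but its order of accuracy, and that of its higher order versions, is derived for smooth interfaces. We prove that singularities do not reduce the order, provided that they are cylindrical. This covers all mean convex initial data in any dimension, and generic surfaces in $\R^3$. For every $p$ we give a threshold dynamics scheme with a uniform time step $h$ whose error is $O(h^p)$ at every regular point of the flow, whatever number of singularities precede it. For $p\geq2$ the error at curvature scale $r$ is at most $Ch^pr^{1-2p}$, down to scales nearly as small as the width of the kernel. The case $p=2$ is a scheme of Zaitzeff, Esedo\=glu, and Garikipati with a limiter added. We also prove that the error of the original algorithm has a complete expansion in powers of $h$ past singularities, so that Richardson extrapolation of its output reaches any order.
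\end{abstract}

\section{Introduction}
This paper concerns the accuracy in time of threshold dynamics after the interface has changed its topology. The method is due to Merriman, Bence, and Osher \cite{mbo}. For $\Sigma\subset\R^d$ let $\chi_\Sigma=2\cdot\mathbf 1_\Sigma-1$, and let
\[
G_\tau(x)=(4\pi\tau)^{-d/2}e^{-|x|^2/4\tau},\qquad T_\tau\Sigma=\{x: G_\tau*\chi_\Sigma(x)\geq0\}.
\]
The motion of $\partial\Sigma^0$ by mean curvature is approximated by iterating $T_h$:

\begin{algorithm}[H]
\caption{Threshold Dynamics of Merriman, Bence, and Osher}
\label{alg:mbo}
Given a time step $h>0$, repeat for $k=0,1,2,\dots$:
\begin{enumerate}
\item Convolution: $\phi=G_h*\chi_{\Sigma^k}$.
\item Thresholding: $\Sigma^{k+1}=\{x:\phi(x)\geq0\}$.
\end{enumerate}
\end{algorithm}

A main reason to prefer this algorithm to front tracking is that it continues through pinch-offs without intervention. Its order of accuracy, however, comes from a Taylor expansion on a smooth interface, as does that of the second order versions in \cite{ruuth,zeg}. When a neck has shrunk to radius $\sqrt h$, the error of one step is comparable to the neck itself, whatever the formal order. Since the equation is parabolic, one might expect this error to spread and to limit the order at all later times. High order schemes would then lose their advantage in the problems for which threshold dynamics is meant.

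We show that this does not happen when the singularities are cylindrical. They are not required to be isolated, nondegenerate, or finite in number. Our results are:
\begin{itemize}
\item For every $p$, a scheme that maps sets to sets, uses only Gaussian convolutions and pointwise operations, and has error $O(h^p)$ on the regular part of the flow, for all time.
\item A complete error expansion on the regular part, for these schemes and for Algorithm \ref{alg:mbo}.
\item For mean convex data, convergence of order arbitrarily close to two in $L^1$ of space-time, with the singular regions included.
\end{itemize}
The reason is that a perturbation made at a small curvature scale $\rho$ affects the regular part of the flow by less than any power of $\rho$. Near the singular set, a crude estimate is therefore enough.

The plan of the paper is the following:
\begin{itemize}
\item Section \ref{sec:pre} reviews earlier work and the ideas taken from it.
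\item Section \ref{sec:flow} collects what is needed about the exact flow.
\item Section \ref{sec:scheme} gives the schemes, the main result (Theorem \ref{thm:main}), and two local properties of the schemes.
\item Section \ref{sec:lin} proves a weighted stability estimate for the linearized flow.
\item Section \ref{sec:proof} proves the error estimates.
\end{itemize}
The Taylor expansions are carried out in the appendix.

\section{Previous Work}
\label{sec:pre}
Evans \cite{evans} and Barles and Georgelin \cite{bg} proved that Algorithm \ref{alg:mbo} converges to the level set flow, past singularities and without a rate. Ishii \cite{ishii} proved the rate $O(h)$ for as long as the flow is smooth; see also Swartz and Yip \cite{sy}. The variational interpretation of Esedo\=glu and Otto \cite{eo} has led to further qualitative convergence results, such as \cite{lo,kl}.

Ruuth \cite{ruuth} observed numerically that Richardson extrapolation gives second order accuracy. Zaitzeff, Esedo\=glu, and Garikipati \cite{zeg} found a way to extrapolate that produces only sets:

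\begin{algorithm}[H]
\caption{Two Kernel Extrapolation of \cite{zeg}}
\label{alg:zeg}
\begin{enumerate}
\item Half step: $\bar\Sigma=T_{h/2}\Sigma^k$.
\item Extrapolation: $\Sigma^{k+1}=\{x:\sqrt2\,G_{h/2}*\chi_{\bar\Sigma}-G_h*\chi_{\Sigma^k}\geq0\}$.
\end{enumerate}
\end{algorithm}

\noindent They showed that it is consistent to second order on smooth interfaces, left its stability open, and tested it on a dumbbell that pinches off. They also gave an energy stable scheme that is second order in the plane. Esedo\=glu and Guo \cite{eg} later found a monotone second order scheme in the plane.

Past singularities, error bounds of low order are known for other methods: see Nochetto and Verdi \cite{nv} for a phase field method and Deckelnick \cite{deck} for finite differences. High order estimates, such as those for parametric finite elements in \cite{kll}, assume a smooth flow. We know of no published result that gives second or higher order in the time step after a singular time.

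Our proof borrows several ideas. The limiter is a filter in the sense of Froese and Oberman \cite{fo}. Comparison with an approximate solution of very high order goes back to Strang \cite{strang}. Section \ref{sec:lin} is modeled on the work of Bamler and Kleiner \cite{bkricci} on Ricci flow, where perturbations are weighted by a large power of the curvature and estimated by a blow-up argument. Hershkovits and White \cite{hw} proved nonfattening by joining time translations near the singular set to barriers on the regular part. The comparison of a diffusion with a profile of the distance function is from \cite{ess,bg}. Finally, we rely on the description of cylindrical singularities in \cite{chh,chhw,bl}.

\section{Motion by Mean Curvature Through Singularities}
\label{sec:flow}
Let $d=n+1\geq2$ and let $\Sigma^0\subset\R^d$ be a compact domain with smooth boundary. Let $\cK\subset\R^d\times[0,\infty)$ be the space-time track of its level set flow, and let $\cM$ be the boundary of $\cK$ relative to $\R^d\times[0,\infty)$. These are compact sets, with time slices $K_t$ and $M_t$. The set $\cM$ is the support of a unit-regular integral Brakke flow \cite{hw}.

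Near a \emph{regular} point, $\cM$ is a smooth mean curvature flow with $\cK$ on one side. The set $\cR$ of regular points contains $M_0\times\{0\}$. On $\cR$, we write $\nu$ for the outward normal, $A$ for the second fundamental form, and $H=\operatorname{div}\nu$. The normal velocity is $V=-H$, and $\partial_t$ is the derivative along normal trajectories. Distances in space-time are measured by $\|(x,t)\|=\max(|x|,|t|^{1/2})$. Throughout, we assume:
\begin{itemize}
\item[(C)] At every singular point, the tangent flows are shrinking cylinders $S^j\times\R^{n-j}$, $1\leq j\leq n$, of multiplicity one.
\end{itemize}
This holds in every dimension if $\Sigma^0$ is mean convex \cite{white1,white2}. It holds for generic $\Sigma^0\subset\R^3$, in particular for a $C^\infty$-dense set \cite{ccms,ccs,bkmult}. Some assumption is needed, since the flow of a smooth surface can be nonunique after a singularity \cite{iw}.

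We use three known facts.
\begin{itemize}
\item[(F1)] If the ball $B(x,R)$ misses $M_t$, then $B(x,\sqrt{R^2-2n\tau})$ misses $M_{t+\tau}$ for $0\leq\tau<R^2/2n$.
\item[(F2)] In a neighborhood of each singular point, $\cM$ is the graph $\{t=a(x)\}$ of a continuous function, and $\cK$ is either $\{t\leq a(x)\}$ or $\{t\geq a(x)\}$.
\item[(F3)] If $X_j\in\cR$ converge to a singular point, then $|H(X_j)|\to\infty$. Center the flow at $X_j$ and dilate it parabolically by $|H(X_j)|$. Then a subsequence converges smoothly and with multiplicity one, on compact subsets of $\R^d\times(-\infty,0]$, to a smooth flow whose mean curvature is bounded and nowhere zero for $t\leq0$.
\end{itemize}
The first is comparison with spheres. The other two are the mean convex neighborhood theorem and the canonical neighborhood theorem. They were proved in \cite{chh} for $d=3$, in \cite{chhw} for necks $S^{n-1}\times\R$, and by Bamler and Lai \cite[Sections 1.2 and 1.3]{bl} for all cylinders. The limits in (F3) are spheres, ancient ovals, and convex translators, possibly times a Euclidean factor.

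As in \cite{cm}, at a singular point $(x,a(x))$ we have
\begin{equation}
\label{eq:crit}
a(y)=a(x)+O(|y-x|^2)\qquad\text{as }y\to x.
\end{equation}
Indeed, otherwise rescaling by $|a(y_j)-a(x)|^{-1/2}$ along a sequence $y_j\to x$ would put $(0,1)$ or $(0,-1)$ in the support of a tangent flow, contrary to (C).

Define the \emph{curvature scale} by $r=(1+H^2)^{-1/2}$ on $\cR$ and $r=0$ on the singular set. By (F3) it is continuous on $\cM$. Extend it to space-time by
\[
s(X)=\min_{Y\in\cM}\big(r(Y)+\|X-Y\|\big).
\]
The function $s$ is $1$-Lipschitz and vanishes exactly on the singular set.

\begin{claim}
\label{claim:chart}
There is $c_*>0$ with the following property. Given $X\in\cR$, move $X$ to the origin, rotate $\nu(X)$ to $e_d$, and dilate parabolically by $1/r(X)$. In the part of $\{|x'|,|x_d|,|t|^{1/2}<c_*\}$ that comes from nonnegative times, $\cK$ becomes a subgraph $\{x_d\leq g(x',t)\}$. Each derivative of $g$ is bounded independently of $X$, and $\frac12\leq r/r(X)\leq2$ on the graph.
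\end{claim}
\begin{proof}
For rescaled times $t\leq0$ this follows by compactness: any sequence in $\cR$ has a subsequence that converges to a regular point or to which (F3) applies. In particular $|\partial_t r^2|\leq C$. Hence the normal trajectory from $X$ continues within $\cR$ for a time $c\,r(X)^2$. For small $c$, the statement for $t\leq0$ at its endpoint gives the full statement at $X$, with a smaller $c_*$.
\end{proof}

We call these coordinates the \emph{chart} at $X$. It follows that $cr\leq s\leq r$ on $\cM$. Fix a small $c_\circ>0$, and define the \emph{tube} as the set of points
\[
(x+\xi\nu(X),t),\qquad X=(x,t)\in\cR,\quad|\xi|<2c_\circ r(X).
\]
At such a point, the \emph{foot} $X$ is unique, $\xi$ is the signed distance to $M_t$, and $cr(X)\leq s\leq2r(X)$. For a function $u$ on $\cR$, let $K_t[u]$ be the set given by $\xi\leq u(X)$ in the tube and equal to $K_t$ outside it. In this definition $u$ is first truncated to $[-c_\circ r,c_\circ r]$. Thus $K_t[u]$ is $K_t$ with its boundary displaced by $u$.

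\section{Extrapolation with a Limiter}
\label{sec:scheme}
Fix an integer $p\geq1$. The Richardson weights $c_m=(-1)^{p-m}m^p/(m!\,(p-m)!)$ satisfy
\begin{equation}
\label{eq:weights}
\sum_{m=1}^pc_m=1,\qquad\sum_{m=1}^pc_mm^{-j}=0\quad(1\leq j\leq p-1).
\end{equation}
For a measurable set $\Sigma$ put
\[
\phi_m[\Sigma]=G_{h/m}*\chi_{T_{h/m}^{m-1}\Sigma},\qquad\psi[\Sigma]=\sum_{m=1}^p\frac{c_m}{\sqrt m}\,\phi_m[\Sigma].
\]

\begin{algorithm}[H]
\caption{Limited Extrapolation of Order $p$}
\label{alg:new}
Given $h>0$ and an exponent $\gamma\in(0,3/2)$, set $\delta=h^\gamma$ and repeat:
\begin{enumerate}
\item Substeps: compute $\phi_1,\dots,\phi_p$ and $\psi$ for the set $\Sigma^k$.
\item Limiting: $\tilde\psi=\max\big(\phi_1-\delta,\ \min(\psi,\phi_1+\delta)\big)$.
\item Thresholding: $\Sigma^{k+1}=\{x:\tilde\psi(x)\geq0\}$.
\end{enumerate}
\end{algorithm}

A step costs $p(p+1)/2$ convolutions. For $p=1$ this is Algorithm \ref{alg:mbo}, whatever $\gamma$ is. For $p=2$ we have $\psi=\sqrt2\phi_2-\phi_1$, so it is Algorithm \ref{alg:zeg} with the limiting step inserted.

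\begin{theorem}
\label{thm:main}
Assume (C), and let $\gamma/3<\varepsilon<1/2$. Let $b=2$ if $p\geq2$, and let $b>2$ be arbitrary if $p=1$. There are smooth functions $v_p,v_{p+1},\dots$ on $\cR$, with $|v_j|\leq C_jr^{1-bj}$, that have the following property. For every $N\geq p-1$ there are $C,h_0>0$ such that, with
\[
u_N=\sum_{j=p}^Nh^jv_j,\qquad e_N=Cr\Big(\frac h{r^b}\Big)^{N+1},
\]
the sets generated by Algorithm \ref{alg:new} satisfy
\begin{equation}
\label{eq:main}
K_{kh}[u_N-e_N]\subset\Sigma^k\subset K_{kh}[u_N+e_N]\qquad\text{within }\{x:s(x,kh)\geq h^{1/2-\varepsilon}\}
\end{equation}
for all $h\leq h_0$ and all $k\geq0$.
\end{theorem}

\begin{corollary}
\label{cor:main}
Under the same assumptions, the following hold for small $h$.
\begin{enumerate}
\item[(a)] Let $p\geq2$. If $x\in\Sigma^k\triangle K_{kh}$ and $s=s(x,kh)\geq h^{1/2-\varepsilon}$, then
\[
\dist(x,M_{kh})\leq Ch^ps^{1-2p}.
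\]
\item[(b)] Let $p\geq1$, and let $J$ be a compact set of times at which $M_t$ is nonempty and has no singular point. For $kh\in J$, the Hausdorff distance between $\partial\Sigma^k$ and $M_{kh}$ is at most $C_Jh^p$.
\item[(c)] Let $t=kh\in J$. Let $d_m$ be the signed distance function of $T_{h/m}^{mk}\Sigma^0$, the output of Algorithm \ref{alg:mbo} with step $h/m$. In a neighborhood of $M_t$ that does not depend on $h$, the function $\sum_{m=1}^pc_md_m$ differs from the signed distance function of $K_t$ by $O(h^p)$.
\item[(d)] If $p\geq2$ and $\Sigma^0$ is mean convex, then $\ h\sum_{k\geq0}|\Sigma^k\triangle K_{kh}|\leq Ch^{2-4\varepsilon}$.
\end{enumerate}
\end{corollary}

In (b) and (c), any number of singular times may precede $J$. In (a) and (d), $\varepsilon$ can be made as small as desired by the choice of $\gamma$. Both results are proved in Section \ref{sec:proof}. We first record two local properties of $\psi$.

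\subsection{Consistency of Algorithm \ref{alg:new}}

\begin{claim}
\label{claim:cons}
Let $f(x',t)$ be smooth on $\R^n\times[-h,0]$ with bounded derivatives, and let $\Sigma=\{x_d\leq f(x',-h)\}$. For every $N$,
\begin{equation}
\label{eq:cons}
-\sqrt{\pi/h}\;\psi[\Sigma](0,f(0,0))=\sum_{i=0}^Nh^iQ_i+O(h^{N+1}).
\end{equation}
Each $Q_i$ is a smooth function of finitely many derivatives of $f$ at $(0,0)$, and the remainder depends only on bounds for the derivatives of $f$. For every $p$, the coefficient $Q_0$ is the value of $V+H$ for the moving graph of $f$ over $(0,0)$. If the graph moves by mean curvature near that point, then $Q_0=\dots=Q_{p-1}=0$.
\end{claim}

The proof is in the appendix.

\subsection{Monotonicity Near a Flat Interface}
Some of the weights $c_m$ are negative, so there is no comparison principle in general. There is one for sets close to a half space, however rough they are. In this subsection we scale so that $h=1$. Call $\Sigma$ \emph{flat} if
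\[
\{x_d<-\kappa\}\subset\Sigma\subset\{x_d\leq\kappa\}.
\]

\begin{claim}
\label{claim:flat}
If $\kappa=\kappa(p,d)>0$ is small enough, then the following hold for flat sets $\Sigma,\Sigma'$.
\begin{enumerate}
\item[(i)] If $\Sigma\subset\Sigma'$, then $\psi[\Sigma]\leq\psi[\Sigma']$ in the slab $|x_d|\leq\kappa$.
\item[(ii)] In this slab, $\psi[\Sigma]$ decreases in every direction within an angle $\pi/4$ of $e_d$.
\item[(iii)] If an arbitrary set $\Sigma''$ agrees with $\Sigma$ in $B(x,\Lambda)$, then $\psi[\Sigma''](x)-\psi[\Sigma](x)=O(\Lambda^{-N})$ for every $N$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $\tau=1/m$ and $\phi=G_\tau*\chi_\Sigma$. Since $\chi_\Sigma=-\operatorname{sign}x_d$ outside the slab, we have
\begin{equation}
\label{eq:flat}
D\phi=-(\pi\tau)^{-1/2}e_d+O(\kappa)\quad\text{for }|x_d|\leq2\kappa,\qquad-\phi\operatorname{sign}x_d\geq c(\kappa)>0\quad\text{for }|x_d|\geq2\kappa.
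\end{equation}
So $T_\tau\Sigma$ is a subgraph. It is flat, because $T_\tau$ is monotone and fixes half spaces. In particular \eqref{eq:flat} holds for $\phi_m[\Sigma]$. Summing gives $D\psi=-\pi^{-1/2}e_d+O(\kappa)$, which proves (ii).

For (i), let $\mu(x')\geq0$ be the length of the vertical section of $\Sigma'\setminus\Sigma$ over $x'$, and let $G'_\tau$ be the Gaussian on $\R^n$. In the slab,
\[
G_\tau*\chi_{\Sigma'}-G_\tau*\chi_\Sigma=(1+O(\kappa))\,(\pi\tau)^{-1/2}\,G'_\tau*\mu(x').
\]
By \eqref{eq:flat}, the vertical sections of $T_\tau\Sigma'\setminus T_\tau\Sigma$ therefore have length $(1+O(\kappa))G'_\tau*\mu$. Iterating,
\[
\phi_m[\Sigma']-\phi_m[\Sigma]=(1+O(\kappa))\sqrt{m/\pi}\;G_1'*\mu .
\]
Hence $\psi[\Sigma']-\psi[\Sigma]=\pi^{-1/2}\big(\sum c_m+O(\kappa)\big)G_1'*\mu\geq0$.

For (iii), we show by induction on $j<m$ that $(T_\tau^j\Sigma\triangle T_\tau^j\Sigma'')\cap B(x,2^{-j}\Lambda)$ has measure $O(\Lambda^{-N})$ for every $N$. If this holds for $j$, the next two convolutions differ by at most $\omega=O(\Lambda^{-N})$ in $B(x,2^{-j-1}\Lambda)$. In that ball the thresholded sets can differ only where the convolution of the flat set has modulus at most $\omega$. By \eqref{eq:flat}, this region meets each vertical line in length $O(\omega)$. This completes the induction, and the case $j=m-1$ gives the bound for $\phi_m$.
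\end{proof}

\section{Stability Past Singularities}
\label{sec:lin}
The linearization of $V+H$ under a normal displacement $v$ is
\[
\cL v=\partial_tv-\Delta v-|A|^2v,\qquad\text{and}\qquad\cL H=0.
\]
Let $\cS_q$ be the space of smooth functions $v$ on $\cR$ such that, in the chart at $X$, the function $r(X)^qv$ and each of its derivatives are bounded independently of $X$. By Claim \ref{claim:chart}, $r^{-q}\in\cS_q$, and $\cL$ maps $\cS_q$ to $\cS_{q+2}$. The point of the next claim is that $q$ may be arbitrarily large. A source that grows like any power of the curvature has a finite effect at every regular point.

\begin{claim}
\label{claim:lin}
Let $q>1$. For every $F\in\cS_{q+2}$ there is $v\in\cS_q$ with $\cL v=F$ on $\cR$ and $v=0$ on $M_0$. There is also $W\in\cS_q$ with
\begin{equation}
\label{eq:W}
W\geq r^{-q},\qquad\cL W\geq r^{-q-2}.
\end{equation}
\end{claim}
\begin{proof}
\emph{Step 1: approximate solutions.} For $l\in\mathbb N$, let $\zeta\in[0,1]$ be a smooth function of $r$ that equals $1$ for $r\geq1/l$ and $0$ for $r\leq1/(2l)$. Divide time into intervals $(t_i,t_{i+1}]$. In $M_{t_i}$, choose a smooth domain that contains $\{r\geq1/(3l)\}$ and is contained in $\{r>1/(4l)\}$. If the intervals are short, the normal flow carries this domain through $(t_i,t_{i+1}]$ within $\cR$, and it keeps the support of $\zeta$ in its interior. On the moving domain solve $\cL v=\zeta F$, with zero lateral values and initial values $\zeta v(\cdot,t_i)$, and extend the solution by zero. Starting from $v=0$ at $t=0$, this defines a function $v^l$. It is smooth and solves $\cL v^l=F$ where $r>1/l$.

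Let $\bar v^l\geq0$ be the function obtained for $F=r^{-q-2}$. By comparison, $|v^l|\leq C\bar v^l$. We will show that
\begin{equation}
\label{eq:apriori}
\sup_l\,\sup_{\cR}\,r^q\bar v^l<\infty.
\end{equation}
Parabolic estimates in the charts then give a subsequential limit $v\in\cS_q$ of the $v^l$, as required. If $\bar v\geq0$ is the limit for $F=r^{-q-2}$, then $W=r^{-q}+C\bar v$ satisfies \eqref{eq:W} for large $C$.

Note that $\bar v^l$ has compact support in $\cR$. It is upper semicontinuous, since it can only jump down at the times $t_i$. Every point where it is positive has a backward neighborhood in which it is smooth and $\cL\bar v^l\leq r^{-q-2}$.

\emph{Step 2: blow-up.} Suppose that \eqref{eq:apriori} fails. Since $\cM$ is compact, for every $j$ there is $l_j$ with
\[
m_j=\max_{\cR}\,e^{-jt}r^q\bar v^{l_j}\geq j.
\]
At a maximum point $X_j$, the function $m_je^{jt}r^{-q}$ touches $\bar v^{l_j}$ from above. Hence, at $X_j$,
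\[
r^{-q-2}\geq\cL(m_je^{jt}r^{-q})\geq m_je^{jt}(jr^2-C)\,r^{-q-2}.
\]
So $r(X_j)\to0$. Rescale at $X_j$ and pass to a subsequence as in (F3). From now on $H$ stands for the modulus of the mean curvature of the rescaled flows. Let $L$ exceed its supremum on the limit flow, and put
\[
y=\frac{\bar v^{l_j}}{\bar v^{l_j}(X_j)\,H},\qquad\cA=\partial_t-\Delta-2\nabla\log H\cdot\nabla.
\]
Since $\cL H=0$, we have $\cL(Hy)=H\cA y$. Fix $R,S>0$ and let $P=\bar B(0,R)\times[-S,0]$. By the choice of $X_j$, and because $m_j\to\infty$, the following hold in $P$ for large $j$:
\begin{equation}
\label{eq:y}
y(0,0)=1,\qquad y\leq2H^{q-1}\leq2L^{q-1},\qquad\cA y\leq o(1)\ \text{ where }y>0.
\end{equation}
Also $|\nabla\log H|\leq CH\leq CL$ by Claim \ref{claim:chart}.

\emph{Step 3: a barrier.} Define $\iota\in(0,1)$ by $2\iota^{q-1}=1/4$. Direct calculation gives
\[
\cA(H^{-2})=-2H^{-2}\big(|A|^2+|\nabla\log H|^2\big)\leq-\frac2n,
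\]
\[
\cA(1+|x|^2)=-2n-4x\cdot\nabla\log H\geq-C'(1+|x|^2),
\]
where $C'$ does not depend on $R$ or $S$. On $P\cap\{H\geq\iota\}$, the function
\[
Z=\frac14+\frac{t+S}{4S}+2L^{q-1}\Big[e^{-\iota^2(t+S)/n}\big(2-\iota^2H^{-2}\big)+e^{C'(t+S)}\,\frac{1+|x|^2}{R^2}\Big]
\]
therefore satisfies $\cA Z\geq1/(4S)$. By \eqref{eq:y}, we have $y\leq Z$ where $H=\iota$, where $t=-S$, and where $|x|=R$. For large $j$, the difference $y-Z$ cannot have a positive maximum anywhere else. So
\[
1=y(0,0)\leq\frac12+4L^{q-1}e^{-\iota^2S/n}+2L^{q-1}R^{-2}e^{C'S}.
\]
This is false if first $S$ and then $R$ are chosen large.
\end{proof}

\section{Error Estimates}
\label{sec:proof}
We trap $\Sigma^k$ by two pairs of barriers. Away from the singular set, they are normal graphs that solve the scheme to very high order. Near it, they are time translates of the exact flow. The two regions overlap, and each pair supplies the boundary conditions for the other.

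\subsection{Scales and Barriers}
Choose $\beta$ and then $\alpha$ with
\[
\frac\gamma3<\beta<\min\Big(\frac\gamma2,\varepsilon\Big),\qquad0<\alpha<\min\Big(\frac\beta6,\ \frac\gamma2-\beta,\ \frac12-\beta\Big).
\]
If $p=1$, lowering $b$ strengthens the theorem, so we may assume $b\leq2+2\beta$. Set
\[
\rho=h^{1/2-\beta},\quad\Lambda=h^{-\alpha},\quad\theta=\rho^2\Lambda^{-2},\quad\eta=\rho\Lambda^{-4},\quad\ell=\Lambda\sqrt h,\quad R=\rho\Lambda^{-1/2}.
\]
Writing $\ll$ when the ratio is a positive power of $h$, we have
\begin{equation}
\label{eq:scales}
\sqrt h\ll\ell\ll\eta\ll\sqrt\theta\ll R\ll\rho\ll\Lambda\rho\ll1,\qquad h^{3\beta}\ll\delta\ll h^{2\beta+2\alpha}\ll h^{\beta+6\alpha}.
\end{equation}
Fix an integer $q\geq\max(3,p)$ with $q\alpha>\beta$, and let $W\in\cS_q$ satisfy \eqref{eq:W}. Constants may depend on $q$, but not on $h$ or $k$. The step $h$ is small, and $O(h^\infty)$ means $O(h^N)$ for every $N$.

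The functions $v_j\in\cS_{bj-1}$ will be constructed in Claim \ref{claim:defect}. With $u_q=\sum_{j=p}^qh^jv_j$, define
\[
w=\Lambda^{-1}\rho^{q+1}W,\qquad u^\pm=u_q\pm w.
\]
Where $r\geq\rho/2$, we have $\lambda:=h/r^b\leq Ch^\beta(\rho/r)^b$, and so
\begin{equation}
\label{eq:sizes}
|u_q|\leq Cr\lambda\leq C\rho h^\beta,\qquad c\,\frac\rho\Lambda\Big(\frac\rho r\Big)^q\leq w\leq C\,\frac\rho\Lambda\Big(\frac\rho r\Big)^q.
\end{equation}
Near the singular set we use the sets
\[
E_t=\{x:(x,t')\notin\operatorname{int}\cK\text{ whenever }|t'-t|\leq\theta\},\qquad I_t=\{x:(x,t')\in\cK\text{ whenever }|t'-t|\leq\theta\}.
\]
We prove the following two statements together, by induction on $k$. In both, $t=kh$.
\begin{itemize}
\item[$(\mathrm A_k)$] Within $\{s(\cdot,t)\geq\rho\}$, we have $K_t[u^-]\subset\Sigma^k\subset K_t[u^+]$.
\item[$(\mathrm B_k)$] Within $\{s(\cdot,t)\leq\Lambda\rho\}$, we have $\{\dist(\cdot,I_t)<\eta\}\subset\Sigma^k\subset\{\dist(\cdot,E_t)\geq\eta\}$.
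\end{itemize}
Statement $(\mathrm A_0)$ holds because the $v_j$ vanish on $M_0$, and $(\mathrm B_0)$ is vacuous. The two phases play symmetric roles, so in the induction step we prove only the right-hand inclusions.

A point of space-time with $s\geq\rho$ is called \emph{far} if its distance from $\cM$ is at least $R$, and \emph{near} otherwise. By Claim \ref{claim:chart}, a near point lies in the tube, with $|\xi|\leq2R$, and its foot satisfies $s-2R\leq r\leq Cs$.

\subsection{Away from the Singular Set}

\begin{claim}
\label{claim:defect}
There are $v_j\in\cS_{bj-1}$, $j\geq p$, which vanish on $M_0$ and do not depend on $h$ or $q$, such that the following holds. Let $X=(x,t)\in\cR$ with $t\geq h$ and $r=r(X)\geq\rho$. Let $x^\pm=x+u^\pm(X)\nu(X)$ and $P^\pm=K_{t-h}[u^\pm]$. Then
\begin{equation}
\label{eq:strict}
\pm\psi[P^\pm](x^\pm)\leq-c\sqrt h\,\frac{w(X)}{r^2},\qquad\big|\phi_1[P^\pm](x^\pm)-\psi[P^\pm](x^\pm)\big|\leq Ch^{3\beta}.
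\end{equation}
\end{claim}
\begin{proof}
For a displacement $u$, define the defect
\[
D[u](X)=-\sqrt{\pi/h}\;\psi\big[K_{t-h}[u]\big]\big(x+u(X)\nu(X)\big).
\]
In the chart at $X$, the time step is $\hat h=h/r^2\leq h^{2\beta}$ and the displacement is $\hat u=u/r$. Suppose that $\hat u$ is small in $C^1$ and has bounded derivatives. Then, in a smaller chart, the displaced sets are the subgraphs of a smooth function $f$. The derivatives of $f$ at the origin are smooth functions of those of $g$ and $\hat u$.

Within distance $\ell$ of the point of evaluation, the graph of $f$ is within $C\ell^2/r=o(\sqrt h)$ of a hyperplane. By Claim \ref{claim:flat}(iii), we may therefore cut $f$ off and extend it to $\R^n$, at a cost $O(h^\infty)$. Claim \ref{claim:cons} now gives
\begin{equation}
\label{eq:D}
rD[u](X)=\sum_{i=0}^q\hat h^iQ_i(g,\hat u)+O(\hat h^{q+1})+O(h^\infty),
\end{equation}
where the $Q_i$ are smooth functions of finitely many derivatives at the origin, and
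\[
Q_0(g,\hat u)=r\cL u+O(\|\hat u\|_{C^2}^2),\qquad Q_i(g,0)=0\quad\text{for }i<p.
\]
The same expansion holds with $\phi_1$ in place of $\psi$ and with the same $Q_0$. Hence $\phi_1$ and $\psi$ differ by $O(\hat h^{3/2})+O(h^\infty)$, which is the second bound in \eqref{eq:strict}.

Insert the formal series $u=\sum_{j\geq p}h^jv_j$ into $r^{-1}\sum_{i\geq0}\hat h^iQ_i$. The result is $\sum_{j\geq p}h^j(\cL v_j-F_j)$. Here $rF_j$ is a finite sum of terms
\[
r^{-2i}\,\Gamma\prod_{l}\partial^{\mu_l}(v_{j_l}/r),\qquad i+\sum_lj_l=j,\quad p\leq j_l<j,
\]
in which $\Gamma$ is a smooth function of the derivatives of $g$, the $\partial^{\mu_l}$ are derivatives in the chart, $r=r(X)$ is a constant, and the product may be empty. If $v_{j_l}\in\cS_{bj_l-1}$, each term is $O(r^{-bj})$, because $b\geq2$ and $r\leq1$. The same bound holds for the derivatives of $rF_j$ in the chart, since the charts at neighboring points differ by a smooth family of similarities with bounded derivatives. So $F_j\in\cS_{bj+1}$.

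The choice of $b$ gives $bj-1>1$ for all $j\geq p$. Claim \ref{claim:lin} thus provides, one after another, functions $v_j\in\cS_{bj-1}$ with $\cL v_j=F_j$ and $v_j=0$ on $M_0$.

Now $\hat h=\lambda r^{b-2}$ and $\hat u_q=\sum\lambda^j(r^{bj-1}v_j)$. For $u=u_q$, the sum in \eqref{eq:D} is therefore a function of $\lambda$ with uniformly bounded derivatives, and its Taylor polynomial of degree $q$ vanishes. Each derivative of $w/r$ in the chart is $O(w(X)/r)$. It follows that
\[
rD[u^\pm]=\pm r\cL w+O\Big(\frac wr\Big(\lambda+\frac wr\Big)\Big)+O(\lambda^{q+1})+O(h^\infty).
\]
By \eqref{eq:W}, $r\cL w\geq cw/r$. By \eqref{eq:sizes}, $w/r$ is comparable to $\Lambda^{-1}(\rho/r)^{q+1}$. This tends to zero, and it is bounded below by a fixed power of $h$. Finally $\lambda^{q+1}\leq Ch^\beta(\rho/r)^{q+1}$. All three error terms are therefore $o(w/r)$, and the first bound in \eqref{eq:strict} follows.
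\end{proof}

\begin{claim}
\label{claim:outer}
If $(\mathrm A_k)$ holds, then $(\mathrm A_{k+1})$ holds at all points with $s\geq2\rho$.
\end{claim}
\begin{proof}
Let $t=kh$, $s(x,t+h)\geq2\rho$, and $x\notin K_{t+h}[u^+]$. Write $P=K_t[u^+]$. By $(\mathrm A_k)$, we have $K_t[u^-]\subset\Sigma^k\subset P$ in $B(x,\ell)$. To get $x\notin\Sigma^{k+1}$, it is enough to show that
\begin{equation}
\label{eq:alt}
\phi_1[\Sigma^k](x)<-\delta,\qquad\text{or else}\qquad\phi_1[\Sigma^k](x)<\delta\ \text{ and }\ \psi[\Sigma^k](x)<0.
\end{equation}
If $(x,t+h)$ is far, then $P$ misses $B(x,\ell)$, since $|u^+|\leq C\rho/\Lambda\ll R$. In that case $\phi_1[\Sigma^k](x)=-1+O(h^\infty)$.

Suppose that $(x,t+h)$ is near, with foot $X$ and $r=r(X)\geq\rho$. Then $x$ lies on the normal line at $X$, above the point $x^+$ of Claim \ref{claim:defect}. In the chart $P$ is a subgraph, so $\phi_1[P]$ decreases along this line up to an error $O(h^\infty)$. Thus
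\begin{equation}
\label{eq:phi}
\phi_1[\Sigma^k](x)\leq\phi_1[P](\bar x)+O(h^\infty)\qquad\text{for every $\bar x$ between $x^+$ and $x$.}
\end{equation}
In $B(x^+,2\ell)$, the boundary of $P$ is within $o(\sqrt h)$ of a hyperplane through $x^+$ whose normal is $\nu(X)+o(1)$. Let $w_*\leq Cw(X)$ be the supremum of $w$ on the chart. There are three cases.

\emph{Case 1: $|x-x^+|\geq\kappa\sqrt h/2$.} Take $|\bar x-x^+|=\kappa\sqrt h/2$ in \eqref{eq:phi}. This gives $\phi_1[\Sigma^k](x)\leq-c<-\delta$.

\emph{Case 2: $w_*\geq\kappa\sqrt h/4$.} Then $r\leq\Lambda\rho$, since otherwise $w_*\leq C\rho\Lambda^{-q-1}\ll\sqrt h$. Hence
\[
\sqrt h\,\frac{w(X)}{r^2}\geq\frac{ch}{(\Lambda\rho)^2}=ch^{2\beta+2\alpha}.
\]
By \eqref{eq:strict}, \eqref{eq:phi}, and \eqref{eq:scales}, we get $\phi_1[\Sigma^k](x)\leq-ch^{2\beta+2\alpha}+Ch^{3\beta}<-\delta$.

\emph{Case 3: neither of these holds.} Measure lengths in units of $\sqrt h$. In $B(x,\ell)$, the sets $\Sigma^k$ and $P$ agree with two nested sets that are flat with respect to the hyperplane above, and $x$ and $x^+$ lie in the slab. Claim \ref{claim:flat} and \eqref{eq:strict} give
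\[
\psi[\Sigma^k](x)\leq\psi[P](x)+O(h^\infty)\leq\psi[P](x^+)+O(h^\infty)<0.
\]
Moreover $\phi_1[\Sigma^k](x)\leq Ch^{3\beta}<\delta$ by \eqref{eq:strict} and \eqref{eq:phi}. So \eqref{eq:alt} holds in every case.
\end{proof}

\subsection{Near the Singular Set}
Here the only property of the scheme that we use is $|\tilde\psi-\phi_1|\leq\delta$. A parallel surface of a strongly curved solution is a strict barrier, and its margin absorbs $\delta$.

\begin{claim}
\label{claim:inner}
If $(\mathrm B_k)$ holds, then $(\mathrm B_{k+1})$ holds at all points with $s\leq\Lambda\rho/2$.
\end{claim}
\begin{proof}
Let $t=kh$, $s(x_*,t+h)\leq\Lambda\rho/2$, and $\dist(x_*,E_{t+h})<\eta$. We show that $\phi_1[\Sigma^k](x_*)<-\delta$.

The singular set is compact and $\Lambda\rho\to0$. So a ball of fixed radius about $(x_*,t)$ lies in one of the neighborhoods in (F2). There $E_{t'}$ is either $\{a\leq t'-\theta\}$ or $\{a\geq t'+\theta\}$. In other words, its track is one closed side of a time translate of $\cM$. At regular points within distance $\rho$ of $(x_*,t)$ we have $r\leq Cs\leq C\Lambda\rho$, and hence
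\[
|H|\geq V_0:=\frac c{\Lambda\rho}.
\]
Put $\sigma=\eta V_0^2/(8n)$. Then $\sigma\sqrt h=ch^{\beta+6\alpha}$ and $\eta V_0\to0$.

Let $\Sigma'=\Sigma^k\cap B(x_*,\eta)$. By $(\mathrm B_k)$ and (F1),
\begin{equation}
\label{eq:avoid}
\dist(\Sigma',E_{t+\tau})\geq\sqrt{\eta^2-2n\tau}\qquad(0\leq\tau\leq2h).
\end{equation}
For $0<\tau<2h$ let
\[
U(\cdot,\tau)=G_\tau*\mathbf 1_{\Sigma'}-\omega,\qquad\omega=\int_{|y|\geq\eta/4}G_{2h}(y)\,dy=O(h^\infty).
\]
Where $U>0$ we have $\dist(x,\Sigma')<\eta/4$, and this distance tends to zero uniformly as $\tau\to0$. Let $\Phi$ be the standard normal distribution function. On $\{U>0\}$ define $z$ by $U=\Phi(z/\sqrt{2\tau})$. The heat equation becomes
\begin{equation}
\label{eq:z}
z_\tau-\Delta z=\frac z{2\tau}\big(1-|Dz|^2\big).
\end{equation}
Since $U\leq1-\omega\leq\Phi(\eta/(8\sqrt h))$, we also have $z\leq\frac\eta4\sqrt{\tau/(2h)}$.

We claim that for every $\mu>0$,
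\begin{equation}
\label{eq:F}
F(x,y,\tau):=z(x,\tau)-|x-y|+\eta+\sigma\tau-\frac\mu{2h-\tau}\leq0\qquad\text{if }U(x,\tau)>0\text{ and }y\in E_{t+\tau}.
\end{equation}
Suppose not. Where $F>0$ we have $|x-y|<2\eta$. As $\tau\to0$, \eqref{eq:avoid} gives $\limsup F\leq-\mu/(2h)$. Away from $\tau=0$, $F$ tends to $-\infty$ as $U\to0$ or $\tau\to2h$. So $F$ has a positive maximum at some $(x,y,\tau)$. By \eqref{eq:avoid}, the distance $L=|x-y|$ lies in $[\eta/2,2\eta]$. Let $e=(x-y)/L$. Varying $x$ gives $Dz=e$ and $z_{ee}\leq0$. In particular $z_\tau=\Delta z$, by \eqref{eq:z}.

The point $y$ is a nearest point of $E_{t+\tau}$ to $x$, so $a(y)=t+\tau\mp\theta$. The point $(y,a(y))\in\cM$ cannot be singular. If it were, we could move $y$ by a small distance $\xi$ in the direction $e$, and stay on the graph by changing $\tau$. By \eqref{eq:crit} the change in $\tau$ is $O(\xi^2)$, so $F$ would increase by $\xi+O(\xi^2)$.

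Thus $y$ lies on a smooth hypersurface moving by mean curvature, with normal $e$. Let $k_i$ be its principal curvatures toward $e$, with directions $e_i$. Its velocity in the direction $e$ is $V=\sum k_i$, and $|V|\geq V_0$. Varying $\tau$ while $y$ moves with the hypersurface gives
\begin{equation}
\label{eq:first}
\Delta z+V+\sigma=\frac\mu{(2h-\tau)^2}>0.
\end{equation}
Next, for a real number $\zeta$, move $x$ by $\xi e_i$, and move $y$ by the distance $(1+\zeta)\xi$ along the hypersurface in the direction $e_i$. The second derivative of $F$ in $\xi$ is
\[
z_{e_ie_i}+(1+\zeta)^2k_i-\zeta^2/L\leq0.
\]
Sum over $i$, add $z_{ee}\leq0$, and choose $\zeta=\operatorname{sign}(V)\,LV_0/(2n)$. Since $|\zeta|\leq1$,
\[
\Delta z+V\leq-(2\zeta+\zeta^2)V+\frac{n\zeta^2}L\leq-|\zeta|V_0+\frac{|\zeta|V_0}2=-\frac{LV_0^2}{4n}\leq-\sigma.
\]
This contradicts \eqref{eq:first} and proves \eqref{eq:F}.

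Take $x=x_*$ and $\tau=h$ in \eqref{eq:F}, and let $\mu\to0$. We find that either $U(x_*,h)\leq0$ or $z(x_*,h)\leq-\sigma h$. In both cases, by \eqref{eq:scales},
\[
\phi_1[\Sigma^k](x_*)\leq2\Phi\big(-\sigma\sqrt{h/2}\big)-1+4\omega\leq-ch^{\beta+6\alpha}<-\delta.\qedhere
\]
\end{proof}

\subsection{Matching the Two Regions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume $(\mathrm A_k)$ and $(\mathrm B_k)$, and now let $t=(k+1)h$. By Claims \ref{claim:outer} and \ref{claim:inner}, the induction step is complete once we show the following:
\begin{itemize}
\item At points with $\rho\leq s\leq2\rho$, statement $(\mathrm B_{k+1})$ implies $(\mathrm A_{k+1})$.
\item At points with $\Lambda\rho/2\leq s\leq\Lambda\rho$, statement $(\mathrm A_{k+1})$ implies $(\mathrm B_{k+1})$.
\end{itemize}
At a far point $(x,t)$, both statements say that $x\in\Sigma^{k+1}$ if and only if $x\in K_t$.

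Let $(x,t)$ be near, with foot $X$ and signed distance $\xi$. Then $|H(X)|$ is comparable to $1/s(x,t)$. Within distance $CR=o(r(X))$ of $X$, the interface is a graph with slope $o(1)$ and velocity $-H(X)(1+o(1))$. So near $x$, the set $E_t$ is the region above a graph that lies $(1+o(1))\,\theta|H(X)|$ above $M_t$. Since $\theta|H(X)|\geq c\rho\Lambda^{-3}\gg\eta$, we obtain
\begin{equation}
\label{eq:match}
\xi\geq2\theta|H(X)|\ \Longrightarrow\ x\in E_t,\qquad\dist(x,E_t)<\eta\ \Longrightarrow\ \xi>\tfrac12\theta|H(X)|.
\end{equation}

If $s\leq2\rho$, then $u^+(X)\geq c\rho\Lambda^{-1}$ by \eqref{eq:sizes}, while $\theta|H(X)|\leq C\rho\Lambda^{-2}$. By \eqref{eq:match}, a point $x\notin K_t[u^+]$ lies in $E_t$, so $(\mathrm B_{k+1})$ gives $x\notin\Sigma^{k+1}$.

If $s\geq\Lambda\rho/2$, then $|u^+(X)|\leq C\rho(h^\beta+\Lambda^{-q-1})\ll\rho\Lambda^{-3}$. By \eqref{eq:match}, a point with $\dist(x,E_t)<\eta$ lies outside $K_t[u^+]$, so $(\mathrm A_{k+1})$ gives $x\notin\Sigma^{k+1}$.

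Thus $(\mathrm A_k)$ holds for all $k$. At the foot of a point of the tube with $s\geq h^{1/2-\varepsilon}$, we have $\rho/r\leq2h^{\varepsilon-\beta}$. Given $N$, choose $q\geq N$ so large that $(\varepsilon-\beta)(q+1)\geq N+1$. Then, at such a foot,
\[
w\leq Crh^{N+1}\leq Cr\lambda^{N+1},\qquad|u_q-u_N|\leq Cr\lambda^{N+1}.
\]
So $(\mathrm A_k)$ implies \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (a) is the case $N=p-1$, since $s$ is comparable to $r$ in the tube. For (b), note that $s$ is bounded below on $\R^d\times J$. So for $kh\in J$ the inclusions \eqref{eq:main} hold in all of $\R^d$, with $u_{p-1}=0$ and $e_{p-1}=O(h^p)$.

For (c), apply the theorem to Algorithm \ref{alg:mbo}, with step $\tau=h/m$ and $N=p-1$. Near $M_t$, the signed distance function of $K_t[\sum_{j=1}^{p-1}\tau^jv_j]$ is a smooth function of $(x,\tau)$ for small $|\tau|$. Signed distance is monotone under inclusion, so $d_m$ differs from this function by $O(h^p)$. Taylor expansion in $\tau$ and \eqref{eq:weights} give the result.

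For (d), we use the volume estimate of Cheeger, Haslhofer, and Naber \cite{chn}. For a mean convex flow and any $\epsilon_0>0$, it states that the $\varrho$-neighborhood of the set of points with regularity scale at most $\varrho$ has space-time volume at most $C\varrho^{4-\epsilon_0}$. Their regularity scale is at most $1/|A|$ and vanishes at singular points. Hence
\[
|\{s\leq\varrho\}|\leq C\varrho^{4-\epsilon_0}\qquad\text{for bounded }\varrho.
\]
Apply (a) with some $\varepsilon'\in(\gamma/3,\varepsilon)$, and let $\varrho_0=h^{1/2-\varepsilon'}$. Since $s$ is Lipschitz and $\sqrt h\leq\varrho_0$, the points with $s\leq\varrho_0$ contribute at most $|\{s\leq2\varrho_0\}|$ to the sum in (d). All other points of $\Sigma^k\triangle K_{kh}$ lie in the tube, where $s\leq2$.

For $\varrho_0\leq\varrho\leq2$, the set $\{\varrho\leq s\leq2\varrho\}$ is covered by $C\varrho^{4-\epsilon_0-(d+2)}$ parabolic balls of radius $c\varrho$. By (a) and Claim \ref{claim:chart}, each of them contributes at most $C\varrho^{d+1}h^p\varrho^{1-2p}$. Summing over $\varrho=2^i\varrho_0$ and using $p\geq2$, we obtain the bound
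\[
C\varrho_0^{4-\epsilon_0}+C\sum_\varrho\varrho^{4-\epsilon_0}(h/\varrho^2)^p\leq C\varrho_0^{4-\epsilon_0}.
\]
For small $\epsilon_0$ this is at most $Ch^{2-4\varepsilon}$.
\end{proof}

\section{Conclusion}
Cylindrical singularities do not lower the order of threshold dynamics on the regular part of the flow, and no refinement of the time step is needed near them. Any order can be reached either by Algorithm \ref{alg:new}, or by extrapolating independent runs of Algorithm \ref{alg:mbo}, each of which is monotone and unconditionally energy stable.

The results concern two phases and discretization in time only. The constants come from a compactness argument and are not explicit. We have not shown that Algorithm \ref{alg:new} decreases an energy when $p\geq2$. The proof uses the limiter in an essential way, and we do not know whether Algorithm \ref{alg:zeg} converges past singularities without it.

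\section{Appendix}
\subsection{Taylor Expansion of One Step}
Let $f:\R^n\to\R$ have bounded derivatives, and let $\Sigma$ be its subgraph. For $\epsilon>0$, integration in the vertical variable gives $G_{\epsilon^2}*\chi_\Sigma(x,f(x)+\epsilon\zeta)=F(x,\epsilon,\zeta)$, where
\[
F(x,\epsilon,\zeta)=\int_{\R^n}G_1'(y)\,\erf\Big(\frac{f(x+\epsilon y)-f(x)}{2\epsilon}-\frac\zeta2\Big)\,dy.
\]
This function is smooth for all real $\epsilon$, including $\epsilon=0$. Its Taylor coefficients in $\epsilon$ at $0$ are smooth functions of $\zeta$ and of finitely many derivatives of $f$ at $x$. The substitution $y\to-y$ shows that $F(x,-\epsilon,-\zeta)=-F(x,\epsilon,\zeta)$. At $\epsilon=\zeta=0$, Gaussian integration gives
\[
F=0,\qquad F_\zeta=-\frac1{\sqrt{\pi(1+|Df|^2)}},\qquad F_\epsilon=-F_\zeta\,\cN[f],\qquad\cN[f]:=\Delta f-\frac{D^2f(Df,Df)}{1+|Df|^2}.
\]
Motion of the graph by mean curvature is the equation $f_t=\cN[f]$.

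Since $F$ is strictly decreasing in $\zeta$, it has a unique zero $\zeta(x,\epsilon)$. This zero is smooth and odd in $\epsilon$. So, with $\tau=\epsilon^2$, the set $T_\tau\Sigma$ is the subgraph of
\begin{equation}
\label{eq:T}
T_\tau f:=f+\epsilon\,\zeta(\cdot,\epsilon)\sim f+\tau\cN[f]+\tau^2\cN_2[f]+\cdots,
\end{equation}
where each $\cN_i[f]$ is a smooth function of finitely many derivatives of $f$. The expansion holds in every $C^l$ norm, uniformly under bounds on the derivatives of $f$.

Likewise, $\epsilon^{-1}F(x,\epsilon,\zeta(x,\epsilon)+\epsilon\xi)$ is smooth, even in $\epsilon$, and zero at $\xi=0$. Hence, for bounded $\xi$,
\begin{equation}
\label{eq:Xi}
G_\tau*\chi_\Sigma\big(x,T_\tau f(x)+\tau\xi\big)=-\sqrt{\tau/\pi}\;\xi\;\Xi(f,\tau,\xi),\qquad\Xi\sim(1+|Df|^2)^{-1/2}+\tau\,\Xi_1+\cdots,
\end{equation}
where each $\Xi_i$ is a smooth function of $\xi$ and of finitely many derivatives of $f$ at $x$.

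\subsection{Proof of Claim \ref{claim:cons}}
Let $\tau=h/m$, $f^0=f(\cdot,-h)$, and $f^j=T_\tau^jf^0$. By \eqref{eq:Xi}, the left side of \eqref{eq:cons} equals $\sum_mc_mD_m$, where
\[
D_m=\frac{f(0,0)-f^m(0)}h\;\Xi(f^{m-1},\tau,\xi),\qquad\xi=\frac{f(0,0)-f^m(0)}\tau.
\]
By \eqref{eq:T} and Taylor expansion of $f$ in time, each $D_m$ has an expansion in powers of $h$ of the kind stated in the claim. Its leading term is
\[
\frac{f_t-\cN[f]}{\sqrt{1+|Df|^2}}=V+H.
\]
Since $\sum c_m=1$, this is $Q_0$.

It remains to show that $\sum c_mD_m=O(h^p)$ when $f_t=\cN[f]$ near $(0,0)$. This follows the classical argument for extrapolating one-step methods \cite[Sections II.8 and II.9]{hnw}. Write
\[
f^j\sim f^0+\sum_{i\geq1}\tau^iP_i(j),\qquad P_i(0)=0.
\]
The increment $P_i(j+1)-P_i(j)$ is the coefficient of $\tau^i$ in $\tau\cN[f^j]+\tau^2\cN_2[f^j]+\cdots$. By induction on $i$, it is a polynomial in $j$ of degree at most $i-1$, and only $\cN$ contributes to that degree. So $P_i(j)=A_ij^i+\cdots$ is a polynomial of degree at most $i$, and $iA_i$ is the coefficient of $t^{i-1}$ in $\cN[f^0+\sum_lA_lt^l]$. The Taylor coefficients in time of the exact solution satisfy the same recursion. Hence $A_i=\partial_t^if(\cdot,-h)/i!$ near $x=0$.

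Now put $j=m=h/\tau$. The terms $A_ih^i$ reproduce $f(0,0)$. Therefore $f(0,0)-f^m(0)$ has an expansion in the monomials $\tau^{i-l}h^l$ with $1\leq l\leq i-1$, and each of these is divisible by $\tau h$. Similarly, putting $j=m-1$ gives an expansion of $f^{m-1}$ in powers of $\tau$ and $h$ with constant term $f^0$. In both expansions the coefficients are bounded and do not depend on $m$.

It follows that $\xi$ has such an expansion without constant term, and that $D_m$ has such an expansion in which every term is divisible by $\tau$. By \eqref{eq:weights}, the terms with $\tau,\dots,\tau^{p-1}$ cancel in $\sum c_mD_m$. What remains is $O(h^p)$. \qed

\end{document}
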